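\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Energy-minimal diffeomorphisms between arbitrary Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jost and Schoen showed that harmonic diffeomorphisms between closed surfaces exist whatever the curvature. We prove the corresponding theorem for $p$-harmonic mappings, for every $p>2$. The result covers all homogeneous isotropic strongly convex energies and all uniformly elliptic frame-indifferent energies of $p$-growth. For compact surfaces of any topology and curvature, every minimizer among monotone mappings is a smooth diffeomorphism over the interior of the target. Interior points can be pressed into the boundary only where the boundary fails to be convex.

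The main new tool is a closed, scale-invariant $2$-form on the matrices of nonnegative determinant, which is positive on the gradient of every solution. It gives a two-sided interior bound for the gradient that does not depend on the sign of any curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Geometric function theory and nonlinear elasticity share a basic existence problem: to find, between two given shapes, a diffeomorphism of least energy. Minimizing sequences have limits that may collapse parts of the domain, and the task is to show that minimality prevents this. The model result is the theorem of Rad\'o, Kneser and Choquet (RKC), see \cite{Du}: \emph{the harmonic extension of a homeomorphism from the unit circle onto a convex curve is a diffeomorphism of the disk.}

For the Dirichlet energy on surfaces the problem is solved. Schoen--Yau \cite{SY} and Sampson \cite{Sa} treated nonpositively curved targets, and Jost \cite{Jo} treated small convex targets. Jost and Schoen \cite{JS} then removed all curvature assumptions: every homotopy class of diffeomorphisms between closed surfaces contains a harmonic diffeomorphism of least energy.

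Much less is known for nonlinear systems. In the plane, RKC theorems were obtained by Alessandrini--Sigalotti \cite{AS} for uncoupled $p$-Laplace equations and by Bauman--Marini--Nesi \cite{BMN} for a class of uniformly elliptic systems. For the $p$-harmonic system they are due to Iwaniec--Koski--Onninen \cite{IKO} and Iwaniec--Onninen \cite{IO2}. Our starting point is the theorem of Adamowicz, J\"a\"askel\"ainen and Koski \cite{AJK} on $p$-harmonic mappings between surfaces. There the domain is a disk of nonpositive curvature, the target is a small convex disk of nonnegative curvature, and the solution is assumed to be $C^{1,\alpha}$ up to the boundary. Those authors also suggest the study of other isotropic energies. For the mean distortion, an energy of a different type, see Martin--Yao \cite{MY}.

\smallskip

The aim of this paper is to prove the Jost--Schoen theorem for nonlinear energies, together with its counterpart for surfaces with boundary. We now describe the setting.

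Let $(M,\sigma)$ and $(N,\rho)$ be smooth, compact, connected Riemannian surfaces, with or without boundary, and fix $p>2$. We consider
\begin{equation}\label{energy}
\E[u]=\int_M W(x,du)\,dV_M .
\end{equation}
Here $W(x,\cdot)$ is defined on linear maps $F:T_xM\to\R^2$ and is \emph{frame-indifferent}, meaning that $W(x,QF)=W(x,F)$ for $Q\in O(2)$. Thus $W(x,du)$ may be computed in any orthonormal frame of $T_{u(x)}N$. We assume one of the following conditions.
\begin{enumerate}
\item[(A1)] \emph{Uniformly elliptic energies.} $W$ is smooth, and in local orthonormal frames of $M$, for some $\Lambda\ge1$,
\[
\Lambda^{-1}(1+|F|)^{p-2}|H|^2\le D_F^2W[H,H]\le\Lambda(1+|F|)^{p-2}|H|^2,\qquad |D_xW|\le\Lambda(1+|F|)^p .
\]
\item[(A2)] \emph{Degenerate isotropic energies.} $W=W(F)$ satisfies $W(QFR)=W(F)$ for $Q,R\in O(2)$. It is positively homogeneous of degree $p$, and it is smooth with positive definite Hessian on $\{F\neq0\}$.
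\end{enumerate}
The norm $|F|$ is the Hilbert--Schmidt norm. Condition (A2) holds for the $p$-harmonic energy $|F|^p$. It also holds for energies that are not functions of $|F|$, such as $(|F|^4+\lambda_1^4+\lambda_2^4)^{p/4}$, where $\lambda_1,\lambda_2$ are the singular values. Condition (A1) holds for the Sacks--Uhlenbeck energy $(1+|F|^2)^{p/2}$, and it allows anisotropic and inhomogeneous materials.

A continuous surjection is \emph{monotone} if all its fibres are connected. Call $\phi\in W^{1,p}(M,N)$ \emph{admissible} if it is monotone, is homotopic to a homeomorphism, and restricts to a monotone map of $\partial M$ onto $\partial N$. Every $W^{1,p}$-homeomorphism is admissible. Following Iwaniec and Onninen \cite{IO1} we minimize among monotone maps, in the class
\[
\cM(\phi)=\{u\in W^{1,p}(M,N):\ u\text{ is monotone and homotopic to $\phi$ relative to }\partial M\}.
\]
We say that $\partial N$ is \emph{convex} on an arc if its geodesic curvature there is nonnegative.

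\begin{theorem}\label{main}
Let $p>2$, assume (A1) or (A2), and let $\phi$ be admissible. Then $\E$ attains its minimum in $\cM(\phi)$, and every minimizer $u$ has the following properties.
\begin{enumerate}
\item[(i)] It maps $u^{-1}(\inte N)$ onto $\inte N$ as a $C^\infty$-diffeomorphism, and it solves the Euler--Lagrange system there.
\item[(ii)] If $\partial N$ is convex near $y\in\partial N$, then $u^{-1}(y)\subset\partial M$.
\end{enumerate}
In particular, if $\partial N$ is empty or convex, then $u:\inte M\to\inte N$ is a diffeomorphism. If moreover $\phi$ is injective on $\partial M$, then $u$ is a homeomorphism of $M$ onto $N$.
\end{theorem}

No assumption is made on the curvature, size or topology of the surfaces. Conjugate points are allowed, and so is the sphere.

\begin{cor}
For $p>2$, every diffeomorphism between closed Riemannian surfaces is homotopic to a smooth $p$-harmonic diffeomorphism that has the least $p$-energy among all diffeomorphisms in the homotopy class.
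\end{cor}

For non-convex targets a minimizer may press part of the domain into $\partial N$. For the Dirichlet energy this is studied in \cite{IO3}. We obtain regularity across the collapsed set, even though the system is degenerate.

\begin{theorem}\label{nonconvex}
Let $p>2$, assume (A2), and let $\phi$ be admissible, with no assumption on $\partial N$. Then $\E$ has a minimizer $u$ in $\cM(\phi)$ that is of class $C^{1,\alpha}_{\rm loc}(\inte M)$ for some $\alpha>0$ and satisfies $du\neq0$ everywhere in $\inte M$. It is a $C^1_{\rm loc}$-limit of diffeomorphisms $\inte M\to\inte N$.
\end{theorem}

The central difficulty under (A2) is to exclude points where $du=0$, since the system degenerates there. In \cite{IKO,AJK} this is done by a minimum principle for the Jacobian. That principle draws its lower bound from the boundary, and on surfaces it needs signs on both curvatures. We replace it by an interior estimate of a different kind.

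Write a $2\times2$ matrix as $Fz=az+b\bar z$. On
\[
\cG=\{F\neq0:\det F\ge0\}=\{a\neq0,\ |b|\le|a|\}
\]
we use the coordinates $a=e^{\xi+i\vartheta}$ and $\mu=\mu_1+i\mu_2=b/a$. For functions $\gamma_1,\gamma_2$ of $|\mu|^2$ put
\begin{equation}\label{omega}
\omega=d\big[(\xi+\gamma_1)\,d\vartheta+\gamma_2\,(\mu_1d\mu_2-\mu_2d\mu_1)\big].
\end{equation}
This $2$-form is invariant under scaling and under rotations of the domain and the target.

\begin{theorem}\label{positive}
Let $W$ be as in (A2), with any degree of homogeneity $p>1$. There are $\gamma_1,\gamma_2\in C^\infty[0,1]$ and $C>0$ such that every smooth planar solution of $\dive DW(Du)=0$ with $Du\in\cG$ satisfies
\[
\frac{|D^2u|^2}{|Du|^2}\,dx_1\wedge dx_2\le C\,(Du)^*\omega .
\]
\end{theorem}

For harmonic maps this reflects the fact that $\log u_z$ and $\overline{u_{\bar z}}/u_z$ are holomorphic. In general it says that the gradient is a quasiregular curve in the sense of Pankka \cite{Pa}. The $\mu$-part of $\omega$ has a bounded primitive, and this leads to a Harnack-type bound for $\log|Du|$. The use of a bounded primitive is borrowed from Gromov's Schwarz lemma \cite{Gr}. Curvature enters the estimate only through lower order terms.

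\smallskip

We comment on the assumptions and on what is not proved. The restriction on $p$ cannot be relaxed to $p>1$. For $p<2$ the $p$-energy of M\"obius maps of the round sphere has infimum zero, and no homeomorphism attains it. Frame indifference is also natural, since the RKC theorem fails for general linear elliptic systems \cite{AN}.

Theorem \ref{main} applies to the traction-free problem as well. Indeed, a minimizer $u$ with free boundary values minimizes in $\cM(u)$. When the Dirichlet problem has only one solution, as it does for the small targets of \cite{AJK}, that solution is our minimizer. In general we do not decide whether our minimizers also have the least energy among non-monotone maps, which Coron and H\'elein \cite{CH} proved for $p=2$. We do not address differentiability at $\partial M$.

Section \ref{s-prelim} collects facts on monotone maps and the Euler--Lagrange system. Theorem \ref{positive} is proved in Section \ref{s-pos}. In Section \ref{s-approx} we approximate a degenerate energy by uniformly elliptic ones that still carry a positive form. Section \ref{s-geom} shows that solutions over a small convex set are diffeomorphisms. It uses Kneser's argument with nodal lines, in the geodesic form that goes back to Heinz \cite{He}. Section \ref{s-conv} contains the interior estimate. The main theorems are proved in Section \ref{s-proof}, by the method of local replacements of \cite{JS}. A uniqueness lemma is deferred to the appendix.

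\section{Monotone Sobolev mappings and the Euler--Lagrange system}\label{s-prelim}

\noindent We view $N$ as a subset of a closed Riemannian surface $N'$, embedded isometrically in a Euclidean space. This defines $W^{1,p}(M,N)$. Since $p>2$, bounded subsets of this space are equicontinuous. For an open set $U\subset\inte M$, the space $W^{1,p}_0(U)$ consists of the functions in $W^{1,p}(M)$ that vanish on $M\setminus U$.

We need two facts about monotone maps, see \cite{Wh}. Under a monotone map between compact metric spaces, the preimage of a connected set is connected. A uniform limit of monotone maps of $M$ onto $N$ is monotone.

\begin{lem}\label{exist}
The class $\cM(\phi)$ is closed under weak convergence in $W^{1,p}$, and $\E$ attains its minimum there.
\end{lem}

\begin{proof}
Weak convergence implies uniform convergence, which preserves monotonicity and the relative homotopy class. The energy is coercive. It is weakly lower semicontinuous because $W$ is convex in $F$.
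\end{proof}

Frame indifference has two consequences. The second one, that all components of a solution satisfy one scalar equation, also underlies \cite{BMN}.

\begin{lem}\label{structure}
Assume (A1) or (A2).
\begin{enumerate}
\item[(a)] If $S$ has operator norm at most $1$, then $W(x,SF)\le W(x,F)$.
\item[(b)] Let $v$ be a smooth solution of the Euler--Lagrange system, with $dv\neq0$ in case (A2). There is a smooth, symmetric, positive definite tensor field $A$ on the domain of $v$ such that
\begin{equation}\label{scalar}
L(f\circ v):=\dive\big(A\nabla(f\circ v)\big)=\tr\big(A\,v^*\Hess f\big)
\end{equation}
for every smooth function $f$ on the target.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because $S$ is a convex combination of orthogonal matrices.

For (b), Schwarz's theorem on smooth invariants \cite{Sc} gives $W(x,F)=w(x,F^TF)$ with $w$ smooth. In case (A2) we apply it after cutting off near $F=0$. Hence $D_FW=FA(x,F)$, where $A(x,F)=2\partial w(x,F^TF)$ is symmetric.

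Let $n$ be a unit vector and $Q=I-2n\otimes n$. Strong convexity gives
\[
4\langle AF^Tn,F^Tn\rangle=\big(D_FW(F)-D_FW(QF)\big):(F-QF)\ge4c\,|F^Tn|^2,
\]
with $c>0$ locally uniform. So $A\ge cI$ for invertible $F$, and by continuity for all $F$ under consideration.

Put $A=A(x,dv)$. The first variation of $\E$ along a vector field $X$ is $\int\tr\big(A\langle\nabla X,dv\rangle\big)$. Taking $X=\eta\,(\nabla f)\circ v$, with $\eta$ a test function, gives \eqref{scalar}.
\end{proof}

We use the following two-dimensional regularity theorem. See \cite{KM}, and \cite[Theorem 1.4]{Be} for a version up to the boundary.

\begin{theorem}\label{regular}
Let $p\ge2$. Let $f(x,y,F)$ be smooth, where $x$ lies in a planar domain, $y\in\R^2$ and $F\in\R^{2\times2}$. Suppose that $f$ and $D^2_Ff$ are comparable to $(1+|F|)^p$ and $(1+|F|)^{p-2}I$, respectively, and that $|D_{x,y}f|\le C(1+|F|)^p$. Then local minimizers of $\int f(x,v,Dv)\,dx$ have locally H\"older continuous gradients.
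\end{theorem}

By difference quotients and Schauder theory, a $C^{1,\alpha}$ solution is $C^\infty$ wherever the integrand is smooth and strongly convex in $F$.

\section{Positivity, the proof of Theorem \ref{positive}}\label{s-pos}

\noindent In this section $W$ is as in (A2), of degree $p>1$. For a pair of matrices $H=(H_1,H_2)$ put
\[
\cC H=H_1e_2-H_2e_1,\qquad \cE_FH=\big(D^2W(F)H_1\big)e_1+\big(D^2W(F)H_2\big)e_2 .
\]
If $F(x)$ is a matrix field and $H_k=\partial_kF$, these are the curl of $F$ and the divergence of $DW(F)$. We write $\omega(H)$ for $\omega_F(H_1,H_2)$. The heart of the matter is a pointwise statement.

\begin{lem}\label{algebra}
For every $F\in\cG$ there are $c_1,c_2\in\R$ such that the form
\begin{equation}\label{family}
\omega=d\xi\wedge d\vartheta+c_1\,d|\mu|^2\wedge d\vartheta+c_2\,d\mu_1\wedge d\mu_2
\end{equation}
satisfies $\omega(H)>0$ for all $H\neq0$ with $\cC H=\cE_FH=0$.
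\end{lem}

\begin{proof}
By invariance we may take $F=\diag(1,t)$ with $0\le t\le1$. We regard $H$ as the first derivative of a matrix field, and subscripts $1,2$ denote partial derivatives.

\smallskip
\noindent\emph{Step 1. The conformal case $t=1$.} Write $a=a'+ia''$. By isotropy,
\[
D^2W(I)=A'(da')^2+A''(da'')^2+B|db|^2
\]
with positive coefficients. The conditions on $H$ read
\[
a_{\bar z}=b_z,\qquad (A'a'+iA''a'')_{\bar z}+Bb_z=0 .
\]
Hence $\big((A'+B)a'+i(A''+B)a''\big)_{\bar z}=0$, and so the Jacobian of $a$ is at least $c|\nabla a|^2$ for some $c>0$. At $F=I$ the form \eqref{family} gives
\[
\omega(H)=\det Da-c_2\big(|b_{\bar z}|^2-|a_{\bar z}|^2\big).
\]
This is positive for $H\ne0$ when $c_2<0$ is small.

\smallskip
\noindent\emph{Step 2. The equations for $t<1$.} Matrices near $F$ can be written smoothly as $R_\alpha\diag(s,t)R_{-\beta}$, where $R_\alpha$ is a rotation. Let $g(s,t)=W(\diag(s,t))$. Then $DW=R_\alpha\diag(g_s,g_t)R_{-\beta}$.

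Multiply $W$ by a constant so that $g_s=1$ at $F$, and put $r=g_t$ and $q=p-1>0$. The function $g$ is strictly convex, symmetric, and even in $t$. Therefore $0\le r<1$, and $r=0$ exactly when $t=0$. At $F$ the conditions $\cC H=\cE_FH=0$ become
\begin{equation}\label{blocks}
\begin{aligned}
t_1&=\alpha_2-t\beta_2,&\qquad (g_s)_1&=r\alpha_2-\beta_2,\\
s_2&=-t\alpha_1+\beta_1,&\qquad (g_t)_2&=-\alpha_1+r\beta_1 .
\end{aligned}
\end{equation}
Let $\zeta=t/s$. Since $rt<1$, the solutions are parametrized freely by the two pairs $(s_1,\zeta_1)$ and $(s_2,\zeta_2)$.

We have $\vartheta=\alpha-\beta$, $\mu=\frac{1-\zeta}{1+\zeta}e^{2i\beta}$ and $\xi=\log s+\log\frac{1+\zeta}2$. So the forms \eqref{family} are exactly the forms
\[
\omega=d\log s\wedge d(\alpha-\beta)+d\zeta\wedge(n_1\,d\alpha+n_2\,d\beta),\qquad n_1,n_2\in\R .
\]
Solving \eqref{blocks} for the derivatives of $\alpha$ and $\beta$ gives $(1-rt)\,\omega(H)=Q_++Q_-$, where
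\begin{align*}
Q_+&=(g_s)_1\big[(1-t)x-(tn_1+n_2)y\big]+t_1\big[(1-r)x+(n_1+rn_2)y\big],&(x,y)&=(s_1,\zeta_1),\\
Q_-&=(g_t)_2\big[(1-t)x+(n_1+tn_2)y\big]+s_2\big[(1-r)x-(rn_1+n_2)y\big],&(x,y)&=(s_2,\zeta_2).
\end{align*}
By homogeneity,
\[
(g_s)_1=qx+g_{st}y,\quad t_1=tx+y\quad\text{in }Q_+,\qquad (g_t)_2=qrx+g_{tt}y,\quad s_2=x\quad\text{in }Q_- .
\]
We must make both quadratic forms positive definite with one choice of $(n_1,n_2)$.

If $t=0$, then $r=g_{st}=0$. With $n_2=0$ we get
\[
Q_+=qx^2+xy+n_1y^2,\qquad Q_-=x^2+g_{tt}(xy+n_1y^2),
\]
and any large $n_1$ works. From now on $0<t<1$.

\smallskip
\noindent\emph{Step 3. Reduction to one inequality.} Put
\[
k_1=\frac{g_{st}}q,\quad k_2=\frac1t,\quad k_3=\frac{g_{tt}}{qr},\quad k_4=0,\qquad T=\frac{1+t}{1-t},\quad R=\frac{1+r}{1-r},\quad z=q\,\frac{1-t}{1-r},
\]
\[
w_1=\frac z{z+t},\quad w_2=\frac t{z+t},\quad w_3=\frac{zr}{1+zr},\quad w_4=\frac1{1+zr}.
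\]
Write $n_1=l+Z/(T+R)$ and $n_2=-l+Z/(T+R)$, with $l\in\R$ and $Z>0$. Up to positive factors,
\[
Q_+=\sum_{i=1,2}w_i(x+k_iy)(x+l_iy),\qquad Q_-=\sum_{i=3,4}w_i(x+k_iy)(x+l_iy).
\]
Here $l_1=l-TZ/(T+R)$ can be prescribed arbitrarily, and
\[
l_2-l_1=l_3-l_4=Z,\qquad l_3-l_1=\lambda Z,\qquad \lambda=\frac{2T}{T+R}\in(0,2).
\]

Let $e_+=k_2-k_1$, $e_-=k_3-k_4$ and $\delta=k_3-k_1$. Euler's identities $g_{ss}+tg_{st}=q$ and $g_{st}+tg_{tt}=qr$ give
\[
k_1=r(1-tk_3),\qquad g_{ss}g_{tt}-g_{st}^2=q^2r\delta .
\]
Thus $\delta>0$ by convexity, and
\begin{equation}\label{cone}
(e_+,e_-,\delta)=\frac1{t(1+rt)}\,(1,\,rt,\,0)+\frac{\delta}{1+rt}\,(rt,\,1,\,1+rt).
\end{equation}
In particular $e_\pm>0$.

Denote by $\bar k_\pm$ and $\bar l_\pm$ the $w_i$-weighted means of the $k_i$ and $l_i$ occurring in $Q_\pm$. Computing discriminants, we see that $Q_+$ and $Q_-$ are positive definite if and only if
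\[
|\bar k_+-\bar l_+|<2\sqrt{w_1w_2e_+Z},\qquad |\bar k_--\bar l_-|<2\sqrt{w_3w_4e_-Z}.
\]
Since $l_1$ is free, both can be arranged as soon as
\begin{equation}\label{Z}
|X-YZ|<2\Sigma\sqrt Z,
\end{equation}
where
\[
X=\bar k_--\bar k_+=\delta-w_2e_+-w_4e_-,\qquad Y=\lambda-w_2-w_4,\qquad \Sigma=\sqrt{w_1w_2e_+}+\sqrt{w_3w_4e_-},
\]
and we used $\bar l_--\bar l_+=YZ$. Inequality \eqref{Z} has a solution $Z>0$ provided that
\begin{equation}\label{key}
\Sigma^2+XY>0 .
\end{equation}
Indeed, take $Z=|X/Y|$ if $XY\neq0$, take $Z$ small if $X=0$, and take $Z$ large if $Y=0$.

\smallskip
\noindent\emph{Step 4. Proof of \eqref{key}.} As a function of $(e_+,e_-,\delta)$, the quantity $\Sigma^2+XY$ is concave and homogeneous of degree one. So it suffices to check \eqref{key} on the two vectors in \eqref{cone}.

For $(1,rt,0)$ put $m=\frac1{z+t}+\frac r{1+zr}$. Then $X=-tm$, $\Sigma^2=ztm^2$ and $zm=2-w_2-w_4$. Hence
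\[
\Sigma^2+XY=tm\,(2-\lambda)>0 .
\]
For $(rt,1,1+rt)$ we have $X=zr(w_2+w_4)$ and $\Sigma^2=zr(w_2+w_4)^2$. Hence
\[
\Sigma^2+XY=zr(w_2+w_4)\,\lambda>0 .\qedhere
\]
\end{proof}

We next choose the coefficients smoothly, allowing an extra parameter.

\begin{lem}\label{select}
Let $W^\tau$, $\tau\in[0,1]$, be a smooth family of integrands as in (A2), of degrees $p_\tau>1$. There are smooth functions $\gamma_1,\gamma_2$ of $(\tau,|\mu|^2)\in[0,1]^2$ and a constant $C$ with the following property. For each fixed $\tau$, the form $\omega^\tau$ given by \eqref{omega} satisfies
\begin{equation}\label{unit}
|H|^2\le C\big(\omega^\tau(H)+C|\cC H|^2+C|\cE^\tau_FH|^2\big)
\end{equation}
for all $H$ and all $F\in\cG$ with $|F|=1$.
\end{lem}

\begin{proof}
By invariance, the set of pairs $(c_1,c_2)$ allowed in Lemma \ref{algebra} depends only on $\tau$ and $m=|\mu|^2$. This set is convex. By compactness of the unit sphere in the space of $H$, an allowed pair remains allowed for nearby $(\tau,m)$. A partition of unity therefore gives smooth allowed functions $c_i(\tau,m)$. Set
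\[
\gamma_1=\int_0^mc_1\,dm',\qquad \gamma_2=\frac1{2m}\int_0^mc_2\,dm' .
\]
Then \eqref{omega} equals \eqref{family}. On the compact set of $(\tau,F,H)$ with $|F|=|H|=1$, the function $\omega^\tau(H)$ is positive wherever $\cC H$ and $\cE^\tau_FH$ vanish. This gives \eqref{unit}.
\end{proof}

Theorem \ref{positive} follows by applying Lemma \ref{select} to a constant family and rescaling.

\section{Uniformly elliptic approximation of a degenerate energy}\label{s-approx}

\noindent An arbitrary regularization of $W$ need not carry a positive form. We therefore pass from $W$ to the Dirichlet integrand very slowly, over many scales.

\begin{lem}\label{approx}
Let $p>2$ and assume (A2). Put $W_0=W$. There are isotropic integrands $W_\ep$, $\ep>0$, satisfying (A1), such that
\[
W_\ep=W\ \text{ for }|F|\ge\ep,\qquad |W_\ep-W|\le C\ep^p,\qquad |F|\,|DW_\ep|\le CW_\ep .
\]
For each $\ep\ge0$ there is a form $\omega_\ep$ of the shape \eqref{omega}, in which $\gamma_1,\gamma_2$ are smooth functions of $(\xi,|\mu|^2)$ with $C^1$-norms at most $C$, such that
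\begin{equation}\label{scaled}
\frac{|H|^2}{|F|^2}\le C\,\omega_\ep(H)+C\,\frac{|\cC H|^2}{|F|^2}+C\,\frac{|F|^2\,|\cE_F^\ep H|^2}{W_\ep(F)^2}\qquad\text{for }F\in\cG\text{ and all }H .
\end{equation}
Here $\cE^\ep$ is formed with $W_\ep$, and $C$ depends only on $W$.
\end{lem}

\begin{proof}
Let $n>0$ be homogeneous of degree one and smooth away from $0$, and let $q>1$. The Hessian of $n^q$ is positive definite exactly when $D^2n$ is positive definite on $\ker Dn$. This condition does not depend on $q$. Hence
\[
W^\tau=\big((1-\tau)|F|^2+\tau W^{2/p}\big)^{p_\tau/2},\qquad p_\tau=2+\tau(p-2),
\]
is a family as in Lemma \ref{select}, joining $|F|^2$ to $W$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For large $K$ put $\tau(s)=\chi(s/K)$ and
\[
W_1(F)=\exp\Big(\int_0^{\log|F|}p_{\tau(s)}\,ds\Big)\;W^{\tau(\log|F|)}\Big(\frac F{|F|}\Big).
\]
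This equals $W$ for $|F|\ge1$, and it is a multiple of $|F|^2$ near $0$. Define $\omega_1$ by \eqref{omega} with the functions $\gamma_i(\tau(\xi),|\mu|^2)$ from Lemma \ref{select}.

Fix $s\in\R$ and rescale the sphere $\{|F|=e^s\}$ to the unit sphere. There, a constant multiple of $W_1$ differs from $W^{\tau(s)}$ by $O(1/K)$ in $C^2$. Likewise $\omega_1$ differs from $\omega^{\tau(s)}$ by $O(1/K)$, because $\xi-\log|F|$ is bounded on $\cG$. Both bounds are uniform in $s$. For large $K$ it follows that $W_1$ has a positive definite Hessian, and that the errors can be absorbed in \eqref{unit}. This proves the assertions for $\ep=1$.

For $\ep>0$ take $W_\ep(F)=\ep^pW_1(F/\ep)$, and replace $\xi$ by $\xi-\log\ep$ in the functions $\gamma_i$. For $\ep=0$, inequality \eqref{scaled} is \eqref{unit} with $\tau=1$, rescaled.
\end{proof}

\section{Geometry of solutions over small convex sets}\label{s-geom}

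\noindent Let $y_0$ be an interior point of $N$, or a boundary point near which $\partial N$ is convex. We use normal coordinates $y$ of $N'$ centred at $y_0$, and write $B_r$ for the geodesic balls about $y_0$. Fix a small $R$ such that $B_R$ is strongly convex. For all sufficiently small $r$ the following statements hold.
\begin{enumerate}
\item[(G1)] The set $D=B_r\cap\inte N$ is a geodesically convex Jordan domain. Its boundary consists of $\partial B_r\cap N$ and $\partial N\cap B_r$.
\item[(G2)] $\Hess|y|^2\ge\rho$ on $\overline{B_r}$. If $w$ is the signed distance to a geodesic that meets $\overline{B_r}$, then $w$ is smooth on $B_R$ and $\Hess w=wS$, where $S$ is a smooth tensor with $|S|\le1/(2r^2)$.
\item[(G3)] The metric $\rho$ extends from $\overline{B_r}$ to a smooth metric $\hat\rho$ on $\R^2$, Euclidean outside $B_R$, for which the radial retraction $\pi:\R^2\to\overline{B_r}$ is $1$-Lipschitz.
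\end{enumerate}
For (G2), note that $\Hess w$ vanishes along the geodesic, so $S$ is bounded independently of $r$. For (G3), take $\hat\rho=\chi\rho+(1-\chi)|dy|^2$, where $\chi$ is a radial cut-off function equal to $1$ on $B_{R/2}$. In polar coordinates $\hat\rho=d\varrho^2+G^2d\theta^2$, and $G(\varrho,\theta)\ge G(r,\theta)$ for $\varrho\ge r$ when $r$ is small.

Now let $u\in\cM(\phi)$ and put
\[
U=u^{-1}(B_r)\cap\inte M .
\]
The open set $u^{-1}(B_r)$ is connected by monotonicity, and hence so is $U$. Also $u(\partial U)=\partial D$. For a map $v$ on $\overline U$ that equals $u$ on $\partial U$, we denote by $\tilde v$ its extension by $u$ to all of $M$.

\begin{prop}\label{nodal}
Let $v:\overline U\to\overline{B_r}$ be continuous, with $v-u\in W^{1,p}_0(U)$. Suppose that $v$ is smooth in $U$ and satisfies \eqref{scalar} there, with $A$ smooth and positive definite. Then $v$ is a diffeomorphism of $U$ onto $D$, and $\tilde v\in\cM(\phi)$.
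\end{prop}

\begin{proof}
\emph{Step 1. A maximum principle.} Let $w$ be as in (G2). Put $e=\tr(A\,v^*\rho)$ and $\psi=2r^2-|v|^2>0$. By \eqref{scalar},
\begin{equation}\label{weq}
L(w\circ v)=c\,(w\circ v),\qquad |c|\le\frac e{2r^2},\qquad L\psi\le-e,
\end{equation}
with $c$ smooth. Thus $(w\circ v)/\psi$ solves a linear elliptic equation whose zero order coefficient is $L\psi/\psi-c\le0$. The strong maximum principle gives the following two statements.
\begin{enumerate}
\item[(a)] The closure of each component of $\{x\in U:w(v(x))>0\}$ contains a point of $\partial U$ at which $w\circ u>0$.
\item[(b)] If $w\le0$ on $\partial D$, then $w\circ v<0$ in $U$.
\end{enumerate}
In (b) we used that $w\circ v\not\equiv0$, since $\partial D$ does not lie on a geodesic.

Let $y\in\overline{B_r}\setminus D$. By convexity, the directions from $y$ to $D$ form an open arc without antipodal points. So some geodesic through $y$ misses $D$, and (b) shows that $v$ omits $y$. Hence $v(U)\subset D$. Moving along geodesics in $\overline D$, we see that $\tilde v$ is homotopic to $u$ in $N$ relative to $\partial M$.

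\smallskip
\noindent\emph{Step 2. Connectedness.} Let $w$ belong to a geodesic that meets $D$. The sets $\Gamma^\pm=\partial D\cap\{\pm w>0\}$ are arcs.

The restriction of $u$ to the compact set $M\setminus U$ is a monotone map onto $(N\setminus B_r)\cup\partial N$. Indeed, its fibres are fibres of $u$ or of $\phi|_{\partial M}$. Therefore the sets
\[
S^\pm=\{x\in M\setminus U:u(x)\in\Gamma^\pm\}
\]
are connected. By (a), the union of $S^\pm$ with $\{x\in U:\pm w(v(x))>0\}$ is connected. It thus lies in a single component of the open set
\[
O^\pm=\tilde v^{-1}\big(B_R\cap\{\pm w>0\}\big).
\]

\smallskip
\noindent\emph{Step 3. The Jacobian does not vanish.} Suppose that $dv(x_0)$ is singular at some $x_0\in U$. Choose a geodesic through $v(x_0)$ whose tangent line contains the image of $dv(x_0)$. Then $w\circ v$ and its gradient vanish at $x_0$.

Apply the Hartman--Wintner theorem \cite{HW} to \eqref{weq}. After a linear change of variables, $w\circ v$ is asymptotic at $x_0$ to a nonzero homogeneous harmonic polynomial of degree at least two. So there are four short segments issuing from $x_0$ on which, in cyclic order, $w\circ v$ has the signs $+,-,+,-$.

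By Step 2 we can join the two positive segments within $O^+$ and the two negative segments within $O^-$. This produces two closed curves that meet only at $x_0$ and cross there. Their intersection number modulo $2$ equals $1$.

On the other hand, $\tilde v$ maps both curves into the contractible set $B_R\cap N$. Since $\tilde v$ is homotopic to a homeomorphism, it is injective on $H_1(M;\mathbb Z/2)$. So both curves are null-homologous, which is a contradiction.

\smallskip
\noindent\emph{Step 4. Conclusion.} The map $v:U\to D$ is a local diffeomorphism. It is proper because $v(\partial U)=\partial D$. It is therefore a covering of the disk $D$ by the connected set $U$, that is, a diffeomorphism. The fibres of $\tilde v$ over $D$ are points, and the remaining fibres are those of $u|_{M\setminus U}$. Hence $\tilde v\in\cM(\phi)$.
\end{proof}

For $v\in u+W^{1,p}_0(U,\R^2)$, let $\E_U[v]$ be the energy of $v$ on $U$, computed with the metric $\hat\rho$.

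\begin{prop}\label{replace}
Assume (A1). Then $\E_U$ has a minimizer in $u+W^{1,p}_0(U,\R^2)$ with values in $\overline{B_r}$. Every such minimizer $v$ is a smooth diffeomorphism of $U$ onto $D$ that solves the Euler--Lagrange system, and $\tilde v\in\cM(\phi)$.
\end{prop}

\begin{proof}
The direct method gives a minimizer. By (G3) and Lemma \ref{structure}(a), its composition with $\pi$ is again a minimizer. In local coordinates, and after adding a constant, the integrand satisfies the hypotheses of Theorem \ref{regular}. So every minimizer is smooth in $U$. Now apply Lemma \ref{structure}(b) and Proposition \ref{nodal}.
\end{proof}

\section{Convergence of the approximating diffeomorphisms}\label{s-conv}

\noindent We now show that the gradients of the approximating maps cannot degenerate in the limit. This is the step where the positive form is used.

\begin{prop}\label{hurwitz}
Let $p>2$ and assume (A2). Let $\Omega\subset\inte M$ be open and connected, and let $\ep_j\ge0$. Let $\rho_j=e^{2f_j}\rho$, where the $f_j$ are smooth and bounded in $C^1(N)$. Let $v_j:\Omega\to N$ be smooth local diffeomorphisms that solve the Euler--Lagrange system of $W_{\ep_j}$ for the target metric $\rho_j$.

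Suppose that the $v_j$ are bounded in $W^{1,p}$ and converge locally uniformly to a nonconstant map $v$. Then $v\in C^{1,\alpha}_{\rm loc}(\Omega)$ for some $\alpha>0$, its differential vanishes nowhere, and $v_j\to v$ in $C^1_{\rm loc}(\Omega)$.
\end{prop}

\begin{proof}
We show that near each point either $v$ is constant, or $v_j$ is bounded in $C^{1,\alpha}$ and $|dv_j|$ is bounded below along a subsequence. The two alternatives hold on disjoint open sets. Since $\Omega$ is connected and $v$ is nonconstant, the second one then holds everywhere. The argument applies to every subsequence, which gives the proposition.

Take isothermal coordinates in $M$ and $N'$, and work in a small disk $B$. In these coordinates $\sigma$ and $\rho_j$ denote the conformal factors. After passing to a subsequence and reflecting, we may assume $\det Dv_j>0$. All constants below are independent of $j$.

\smallskip
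\noindent\emph{Step 1. The differential inequality.} Drop the index $j$, and put $\theta=(\rho(v)/\sigma)^{1/2}$ and $F=\theta Dv\in\cG$. The Euler--Lagrange system is
\[
\dive\big(\sigma\theta\,DW_\ep(F)\big)=\tfrac12\,\sigma\,\big(DW_\ep(F):F\big)\,(\nabla\log\rho)(v).
\]
Since $|\nabla\log\theta|\le C(1+|Dv|)$, the pair $H=\nabla F$ satisfies
\[
|\cC H|\le C(1+|Dv|)\,|F|,\qquad |\cE^\ep_FH|\le C(1+|Dv|)\,\frac{W_\ep(F)}{|F|}.
\]

Choose a branch of $\vartheta$ on $B$, and let $Y=(\xi,\vartheta,\mu)$ be the coordinates of $F$. The map $Y$ takes values in the convex set $\R^2\times\{|\mu|\le1\}$, and $|\nabla Y|$ is comparable to $|\nabla F|/|F|$. So \eqref{scaled} gives
\begin{equation}\label{qr}
|\nabla Y|^2\le C\,Y^*\omega_\ep+k^2,\qquad k=C(1+|Dv|),
\end{equation}
where we identify $2$-forms with functions. The function $k$ is bounded in $L^p(B)$.

Write $Y^*\omega_\ep=dP\wedge d\vartheta+d\kappa$, where $P=\xi+\gamma_1$ and $\kappa=\gamma_2(\mu_1d\mu_2-\mu_2d\mu_1)$. Then
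\[
\big|P-\log|F|\big|\le C,\qquad |\nabla P|+|\kappa|\le C|\nabla Y| .
\]

\smallskip
\noindent\emph{Step 2. A weighted Caccioppoli estimate.} Let $h:\R\to\R$ be smooth, with $h'>0$ and $|h''|\le h'/K$. We have
\[
h'(P)\,Y^*\omega_\ep=d\big(h(P)\,d\vartheta+h'(P)\,\kappa\big)-h''(P)\,dP\wedge\kappa .
\]
Multiply \eqref{qr} by $\eta^2h'(P)$, where $\eta\in C_0^\infty(B)$, and integrate by parts. The term with $h''$ is at most $CK^{-1}\int\eta^2h'(P)|\nabla Y|^2$. We fix $K\ge1$ so large that it is absorbed by the left-hand side. Young's inequality then gives
\begin{equation}\label{cacc}
\int\eta^2h'(P)|\nabla Y|^2\le C\int|\nabla\eta|^2\Big(\frac{h(P)^2}{h'(P)}+h'(P)\Big)+C\int\eta^2h'(P)\,k^2 .
\end{equation}

\smallskip
\noindent\emph{Step 3. The alternative.} Take $h(P)=\int_{-\infty}^P(K^2+s^2)^{-1}ds$. Then $h^2/h'\le C(1+P_+^2)$, where $P_+=\max(P,0)$. Since $P_+\le C+|F|$, the right-hand side of \eqref{cacc} is bounded. Therefore the functions
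\[
\Psi_j=\operatorname{arsinh}(P_j/K)
\]
have gradients bounded in $L^2(\frac12B)$. Their means over $\frac12B$ are bounded above.

Suppose the means tend to $-\infty$. By Poincar\'e's inequality, $F_j\to0$ in measure on $\frac12B$, and hence in $L^1$. So $v$ is constant on $\frac12B$.

Otherwise a subsequence of $\Psi_j$ is bounded in $W^{1,2}(\frac12B)$. Since $|P_j|\le Ke^{|\Psi_j|}$, Trudinger's inequality bounds $P_j$ in $L^2(\frac12B)$. Applying \eqref{cacc} with $h(P)=P$ now bounds $\nabla Y_j$ in $L^2(\frac14B)$.

\smallskip
\noindent\emph{Step 4. H\"older continuity.} In the coordinates $Y$, the form $\omega_\ep$ is closed and has bounded coefficients on a convex set. For each point $Y_0$ of that set, the Poincar\'e lemma provides a primitive whose norm is at most $C|Y-Y_0|$.

Take concentric disks $B_s\subset B_{2s}\subset\frac14B$, and let $Y_0$ be the mean of $Y$ over $B_{2s}\setminus B_s$. Integrate \eqref{qr} against a cut-off function equal to $1$ on $B_s$. Poincar\'e's inequality on the annulus gives
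\[
\int_{B_s}|\nabla Y|^2\le C\int_{B_{2s}\setminus B_s}|\nabla Y|^2+Cs^{2-4/p}.
\]
By hole filling and Morrey's lemma, the $C^\alpha$-seminorms of $Y_j$ on $\frac18B$ are bounded for some $\alpha>0$. Together with the $L^2$ bound on $P_j$, this bounds $\xi_j$ from both sides. Hence $F_j$ and $Dv_j$ are bounded in $C^\alpha(\frac18B)$ and bounded away from zero there.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{nonconvex}}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{main}]
A minimizer exists by Lemma \ref{exist}. Let $u$ be any minimizer, and let $y_0$, $D$ and $U$ be as in Section \ref{s-geom}. In case (A2) we take $r$ small enough for Lemma \ref{unique}. We claim that $u$ is a smooth solution on $U$ and maps $U$ diffeomorphically onto $D$.

\smallskip
\noindent\emph{Case (A1).} Let $v$ be given by Proposition \ref{replace}. Since $\tilde v\in\cM(\phi)$, we have $\E_U[u]\le\E_U[v]$. So $u|_U$ is itself a minimizer of $\E_U$ with values in $\overline{B_r}$. The claim follows from Proposition \ref{replace}.

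\smallskip
\noindent\emph{Case (A2).} Apply Proposition \ref{replace} to $W_\ep$. This gives diffeomorphisms $v_\ep:U\to D$ with $v_\ep-u\in W^{1,p}_0(U)$. Comparison with $u$ shows that they are bounded in $W^{1,p}(U)$. Along a sequence $\ep\to0$ they converge, weakly and uniformly on $\overline U$, to a map $v$. This map equals $u$ on $\partial U$, so it is not constant.

By Proposition \ref{hurwitz}, the convergence is in $C^1_{\rm loc}(U)$, the limit is $C^{1,\alpha}_{\rm loc}$, and $dv\neq0$. Recall that $W_\ep=W$ for $|F|\ge\ep$. Hence $v$ solves the Euler--Lagrange system of $W$. That system is nondegenerate along $v$, so $v$ is smooth.

Lemma \ref{structure}(b) and Proposition \ref{nodal} now show that $v$ is a diffeomorphism onto $D$ and that $\tilde v\in\cM(\phi)$. Thus $\E_U[u]\le\E_U[v]$, and Lemma \ref{unique} gives $u=v$ on $U$. The claim is proved.

\smallskip
Since $u(\partial M)=\partial N$, the set $u^{-1}(\inte N)$ lies in $\inte M$. Letting $y_0$ range over $\inte N$, we obtain (i). If $y_0\in\partial N$, the claim gives $u(U)\subset\inte N$. So no interior point of $M$ is mapped to $y_0$, which is (ii). The last assertions follow, because a continuous bijection between compact surfaces is a homeomorphism.
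\end{proof}

\begin{proof}[Proof of Theorem \ref{nonconvex}]
By Theorem \ref{main} we may assume that $\partial N\neq\emptyset$. Let $d$ be the distance to $\partial N$, and let $-\kappa_0$ be a lower bound for the geodesic curvature of $\partial N$. Take $\chi\in C_0^\infty([0,1))$ with $\chi'(0)=-\kappa_0$, and put
\[
f_j=j^{-1}\chi(jd),\qquad \rho_j=e^{2f_j}\rho .
\]
For large $j$ the functions $f_j$ are smooth. They are bounded in $C^1$ and tend to zero uniformly. Their outer normal derivative on $\partial N$ is $\kappa_0$, so $\partial N$ is convex for $\rho_j$.

By Theorem \ref{main}, the energy $\E_j$ defined by $\rho_j$ has a minimizer $u_j\in\cM(\phi)$, which is a diffeomorphism between the interiors and solves the Euler--Lagrange system. By homogeneity of $W$, the ratio $\E_j/\E$ tends to $1$ uniformly on $\cM(\phi)$. So $(u_j)$ is a minimizing sequence for $\E$. By Lemma \ref{exist}, a subsequence converges uniformly to a minimizer $u$. Proposition \ref{hurwitz}, with $\ep_j=0$ and $\Omega=\inte M$, gives the remaining assertions.
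\end{proof}

\appendix

\section{Uniqueness for solutions with small range}

\noindent The following lemma adapts to (A2) the argument of Fardoun and Regbaoui \cite{FR}, which is also used in \cite[Appendix A]{AJK}. We keep the notation of Section \ref{s-geom}.

\begin{lem}\label{unique}
Let $p>2$ and assume (A2). If $r$ is small enough, depending only on $W$ and $N'$, then the following holds. Let $u,v\in W^{1,p}(U,\overline{B_r})$ with $u-v\in W^{1,p}_0(U)$. Suppose that $v$ is a weak solution of the Euler--Lagrange system and that $dv\neq0$ almost everywhere. If $\E_U[u]\le\E_U[v]$, then $u=v$.
\end{lem}

\begin{proof}
In normal coordinates the integrand is $f(y,F)=W(\rho(y)^{1/2}F)$. Since $p>2$, the Euler--Lagrange system may be tested with any element of $W^{1,p}_0(U)$. Put $\eta=u-v$ and
\[
I=\int_U|dv|^{p-2}|d\eta|^2,\qquad J=\int_U|dv|^p|\eta|^2 .
\]
The constants $c$ and $C$ below do not depend on $r$.

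First test the system with $|\eta|^2v$. Since $D_Ff:F=pf\ge c|F|^p$ and $|v|\le r$, we obtain
\[
cJ\le Cr\sqrt{IJ}+CrJ .
\]
Hence $J\le Cr^2I$ for small $r$.

Next, Taylor's formula gives
\begin{align*}
f(u,du)-f(u,dv)-D_Ff(u,dv):d\eta&\ge c\,|dv|^{p-2}|d\eta|^2,\\
\big|\big(D_Ff(u,dv)-D_Ff(v,dv)\big):d\eta\big|&\le C\,|\eta|\,|dv|^{p-1}|d\eta|,\\
\big|f(u,dv)-f(v,dv)-D_yf(v,dv)\cdot\eta\big|&\le C\,|\eta|^2|dv|^p .
\end{align*}
We add the three expressions and integrate. The first variation at $v$ in the direction $\eta$ vanishes, so
\[
\E_U[u]-\E_U[v]\ge cI-C\sqrt{IJ}-CJ\ge(c-Cr)\,I .
\]
For small $r$ this forces $I=0$. Thus $d\eta=0$, and $\eta=0$.
\end{proof}

\end{document}
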